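\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs,fullpage,enumerate}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{introtheorem}{Theorem}
\renewcommand{\theintrotheorem}{\Alph{introtheorem}}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\GSp}{GSp}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\rem}{rem}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\loc}{loc}
\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\Zp}{\ZZ_p}
\newcommand{\Qp}{\QQ_p}
\newcommand{\Af}{\mathbf{A}_{\mathrm f}}
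\newcommand{\bT}{\mathbf{T}}
\newcommand{\br}{\mathbf{r}}
\newcommand{\bj}{\mathbf{j}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fF}{\mathfrak{F}}
\newcommand{\fX}{\mathfrak{X}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\Vb}{\overline{V}}
\newcommand{\wC}{\widetilde{C}}
\newcommand{\wH}{\widetilde{H}}
\newcommand{\ur}{\mathrm{ur}}
\newcommand{\rel}{\mathrm{rel}}
\newcommand{\Kl}{\mathrm{Kl}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\sph}{\mathrm{sph}}
\newcommand{\Ha}{\mathrm{Ha}}
\newcommand{\f}{\mathrm{f}}
\newcommand{\Sha}{\mathrm{III}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\newcommand{\mychapter}[1]{\bigskip\begin{center}\Large\bfseries #1\end{center}}

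\title{Integral Selmer bounds for $\GSp(4)$ at Klingen-ordinary primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove one inclusion of the Iwasawa main conjecture for the spin Galois representation of a generic cusp form on $\GSp(4)$, without inverting $p$, at primes where the form is only Klingen-ordinary. We impose three conditions on the residual representation. The level is arbitrary and the weight need not be cohomological. In analytic rank $0$ we deduce that the Selmer group with divisible coefficients is trivial for almost all such primes. In particular, the Tate--Shafarevich group of a modular abelian surface $A/\QQ$ with $\End_\QQ(A)=\ZZ$ and $L(A,1)\ne0$ has no $p$-torsion for all but finitely many ordinary primes $p$.
\end{abstract}

\maketitle

\mychapter{Introduction}

\section{Aims of this paper}

The main conjecture for a Siegel eigenform of genus 2 compares a $p$-adic spin $L$-function with a Selmer group. Both objects exist as soon as the form is ordinary at $p$ for the Klingen parabolic. Under this same condition, Loeffler and Zerbes \cite{LZ26} have computed the $p$-adic regulators of the Euler system of \cite{LSZ22}. Their formula concerns non-critical twists of forms of fairly regular weight. To reach the critical twists, and so to bound Selmer groups, they deform it in a Hida family. That step requires the form to be ordinary for the Borel subgroup, and their resulting bound holds only up to a power of $p$.

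We shall draw the arithmetic consequences of the regulator formula by another route, which needs neither a family of eigenforms nor an Euler system in the $p$-cyclotomic direction. It gives an integral bound at Klingen-ordinary primes, and it applies equally in the non-cohomological weights. The bound is uniform enough in $p$ to show that, in analytic rank $0$, the $p$-part of the Tate--Shafarevich group is trivial for almost all of the primes considered.

\section{Main results of the paper}\label{sect:results}

Let $\Pi$ be a globally generic cuspidal automorphic representation of $G=\GSp_4/\QQ$, of general type and with central character of finite order. We suppose that $\Pi_\infty$ is a discrete series, or limit of discrete series, of weight $(r_1+3,r_2+3)$ with
\[ r_1\ge r_2\ge -1, \]
and we put $d=r_1-r_2$. The weights with $r_2=-1$ are not cohomological, and abelian surfaces have $r_1=r_2=-1$.

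Let $p$ be an odd prime, and embed the coefficient field of $\Pi$ in a large finite extension $L/\Qp$ with ring of integers $\cO$. Let $V_\Pi$ be the spin Galois representation, normalised as in \cite{LZ26}. We call $\Pi$ \emph{Klingen-ordinary} if the following hold: $\Pi_p$ is unramified; its Hecke parameters $\alpha,\beta,\gamma,\delta$ satisfy $v_p(\alpha\beta)=r_2+1$; and $V_\Pi$ is crystalline at $p$ with these Frobenius eigenvalues, and has a local subrepresentation $V_\Pi^\circ$ with eigenvalues $\alpha,\beta$ and Hodge--Tate weights $0,-1-r_2$. The last condition follows from the other two unless $r_2=-1$ and $\alpha=\beta$ \cite[Proposition 3.5.1]{LZ21}. It always holds for an abelian surface with good ordinary reduction.

We say that $p$, or more precisely the chosen embedding, is \emph{admissible} if $\Pi$ is Klingen-ordinary and the residual representation $\Vb_\Pi$ has the following properties.
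\begin{enumerate}
\item[(H1)] $\Vb_\Pi$ is absolutely irreducible.
\item[(H2)] Some element of $G_{\QQ(\mu_p)}$ acts on $\Vb_\Pi$ without the eigenvalue $1$.
\item[(H3)] The character $\det\Vb{}^\circ_\Pi$ of the inertia group $I_p$ occurs only once in $(\wedge^2\Vb_\Pi|_{I_p})^{\mathrm{ss}}$.
\end{enumerate}
Conditions (H1) and (H2) hold if the residual image contains $\operatorname{Sp}_4(\mathbf F_p)$. By Fontaine--Laffaille theory, (H3) holds once $p>2(r_1+r_2+3)+1$.

Put $V=V_\Pi^*(-1-r_2)$, choose a stable lattice $T\subset V$, and let $T^+\subset T$ be the annihilator of $V_\Pi^\circ$. Let $\Lambda=\cO[[\Zp^\times]]$. We write $\wH^2_{\mathrm{Iw}}(T)$ for the degree 2 cohomology of Nekov\'a\v r's Selmer complex over $\QQ(\mu_{p^\infty})$, with unramified conditions away from $p$ and the condition given by $T^+$ at $p$. Its characteristic ideal is taken to be zero on any component of $\Lambda$ where the module is not torsion.

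The $p$-adic $L$-function $\cL_p(\Pi)\in\Lambda[1/p]$ of \cite{LPSZ21,LZ21} is assembled from cup products $\cL_\eta(\ft)$. Here $\eta$ is a coherent cohomology class belonging to $\Pi$, and $\ft$ is a choice of test data away from $p$. When $\eta$ and $\ft$ are integral, $\cL_\eta(\ft)$ lies in $\Lambda$. The definitions are recalled in \S\ref{sect:recall}.

\begin{introtheorem}\label{thmA}
Suppose $p$ is admissible. Then $\operatorname{char}_\Lambda\wH^2_{\mathrm{Iw}}(T)$ divides $\cL_\eta(\ft)$ in $\Lambda$, for all integral $\eta$ and $\ft$. In particular it divides $\cL_p(\Pi)$ in $\Lambda[1/p]$.
\end{introtheorem}

No condition is placed on the slope of $\alpha$. Specialising, we obtain the Bloch--Kato conjecture in analytic rank $0$.

\begin{introtheorem}\label{thmB}
Suppose $p$ is admissible. Let $0\le j\le d$, and let $\rho$ be a character of $\Zp^\times$ of finite order. Then $\dim H^1_\f(\QQ,V(-j-\rho))$ is at most the order of vanishing of $\cL_p(\Pi)$ at $j+\rho$. This dimension is $0$ if $L(\Pi\otimes\rho^{-1},\frac{1-d}2+j)\ne0$.
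\end{introtheorem}

In the next result the prime varies. The statement is the one predicted by the Tamagawa number conjecture, since the algebraic part of a non-zero $L$-value is a unit at almost all primes.

\begin{introtheorem}\label{thmC}
Let $0\le j\le d$, and suppose $L(\Pi,\frac{1-d}2+j)\ne0$. Then
\[ H^1_\f\big(\QQ,(V/T)(-j)\big)=0 \]
for all but finitely many admissible primes of the coefficient field.
\end{introtheorem}

Call an abelian surface $A/\QQ$ with $\End_\QQ(A)=\ZZ$ \emph{modular} if $L(A,s)$ agrees with $L(\Pi,s-\frac12)$, up to finitely many Euler factors, for some $\Pi$ as above with $r_1=r_2=-1$. Endomorphisms defined over $\overline\QQ$ are allowed.

\begin{introtheorem}\label{thmD}
Let $A/\QQ$ be a modular abelian surface with $\End_\QQ(A)=\ZZ$, and let $F/\QQ$ be a finite abelian extension. All but finitely many primes of good ordinary reduction are admissible. If $L(A/F,1)\ne0$, then for all but finitely many of these primes
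\[ \operatorname{Sel}_{p^\infty}(A/F)=0,\qquad\text{and hence}\qquad \Sha(A/F)[p^\infty]=0. \]
\end{introtheorem}

The ordinary primes have positive density, and density one if $\End(A_{\overline\QQ})=\ZZ$ \cite{Saw16}. So $A(F)$ is also finite.

We do not prove the reverse inclusion in the main conjecture, and we prove nothing at primes which are not admissible. In particular, Theorem \ref{thmD} falls short of the finiteness of the whole of $\Sha(A/F)$.

\subsection*{Relations to other work}

In \cite{LZ26}, the last assertions of Theorems \ref{thmA} and \ref{thmB} are proved for Borel-ordinary $\Pi$ of level one with $r_1-r_2\ge6$ and big image. The closest earlier result is in the sequel \cite{LZ21}, which removes the restrictions on level and weight. It keeps Borel-ordinarity and big image, and for $r_2=-1$ it is conditional on a conjectural ``deformability'' property of $\Pi$ at $p$. Under those hypotheses it gives one inclusion of the main conjecture, and the finiteness of $A(\QQ)$ and $\Sha(A/\QQ)[p^\infty]$. Neither paper needs our condition (H3). The paper \cite{LZ21} normalises its integral conjecture by means of twists, and we do not compare that normalisation with ours. A Kolyvagin-system method for non-ordinary primes is developed in \cite{LZ25}, where its application to $\GSp_4$ is left for later work. Sweeting \cite{Swe25} treats the central value in weight $(3,3)$ by level raising.

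Several of our tools are borrowed. Cohomology patched along an ultrafilter was introduced into the theory of Euler systems by Sweeting \cite{Swe20}. Limits of tame twists of $L$-values are the horizontal $p$-adic $L$-functions of Kriz and Nordentoft \cite{KN23}, and the pairings of \S\ref{sect:generic} are tame heights in the sense of Mazur and Tate \cite{MT87}. The use of commutators to make such pairings generic, in place of a big image hypothesis, appears in work of Xu \cite{Xu26}. He attributes it to a manuscript of OpenAI and to Fan and Wan; see \cite[\S\S1.5, 1.7]{Xu26}. Proposition \ref{prop:generic} is a version of that argument, in which a tame variable plays the part of their cyclotomic variable. Changing the weight by the Hasse invariant is classical, and is used throughout \cite{Pil20}. What we add is the observation that generic tame twists allow a divisibility known only after inverting $p$ to be carried across a congruence.

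\section{Strategy}

\begin{enumerate}
\item We twist by characters of $p$-power order, ramified at a bounded number of auxiliary primes, and let the order tend to infinity. In the limit the Selmer complex has a determinant $D(X)$, which is a power series over a deformation ring of $\Vb_\Pi$. The auxiliary primes can be chosen so that $D(X)$ is non-zero modulo the maximal ideal of that ring.
\item The twisted Eisenstein classes give a power series $E(X)$ with coefficients in coherent $H^1$. A power of the Hasse invariant makes $E(X)$ congruent, modulo $p^n$, to its analogue $E'(X)$ in a very regular weight. The cyclotomic twist then lies in the range of the regulator formula.
\item For each eigenform in that weight, the regulator formula shows that $D$ divides $E'$, up to Euler factors at the bad primes and an uncontrolled power of $p$.
\item By the first step, we can divide by $D$ with remainder. The remainder of $E'$ is $p$-power torsion, hence zero, and so the remainder of $E$ vanishes modulo every $p^n$. The Euler factors are removed by adding further auxiliary primes.
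\end{enumerate}

\section{Notation and conventions}

\begin{itemize}
\item $\varpi$ is a uniformiser of $\cO$ and $k$ is its residue field. The symbol $\cO'$ denotes the integers of a finite extension $L'/L$. A \emph{coefficient ring} is a complete Noetherian local $\cO$-algebra with finite residue field.
\item $G_S$ is the Galois group of the maximal extension of $\QQ$ unramified outside $S\cup\{\infty\}$, and $G_v\supset I_v$ are decomposition and inertia groups. The cyclotomic character has Hodge--Tate weight $1$.
\item Characters of $\Zp^\times$ are written additively, and $\bj$ is the universal one.
\item $H=\GL_2\times_{\GL_1}\GL_2$ is embedded in $G$ as in \cite{LZ26}, and $\mu$ is the symplectic multiplier.
\item We fix a non-principal ultrafilter on the positive integers. Limits in $\nu$, and the phrase ``for almost all $\nu$'', refer to it.
\item Like the works cited, we use Arthur's classification for $\GSp_4$. We also use that $V_\Pi$ is symplectic with odd multiplier, so that complex conjugation has trace $0$; for $r_2=-1$ see \cite{Wei22}.
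\end{itemize}

Until \S\ref{sect:applications} we fix an admissible $p$, an integer $j_0$, and a finite set $S$ of primes containing $p$ and the primes where $\Pi$ ramifies. Let $\Lambda_0$ be the local factor of $\Lambda$ which carries the characters $j\equiv j_0\bmod (p-1)$. Let $\Vb\supset\Vb{}^+$ be the reductions of $T(-j_0)\supset T^+(-j_0)$. Let $\sigma_0$ be an element as in (H2). Replacing $\sigma_0$ by its prime-to-$p$ part, we may suppose that it is trivial on every pro-$p$ extension of $\QQ(\mu_p)$.

\mychapter{Step 1: Selmer complexes in tame families}

\section{Patched cohomology}

\subsection{Systems of auxiliary primes}

\begin{definition}
A \emph{system} $\fa$ of rank $r\ge0$ consists of the following data, for almost all $\nu$: distinct primes $\ell_{1,\nu},\dots,\ell_{r,\nu}\notin S$, congruent to $1$ modulo $p^\nu$, whose Frobenius elements do not have the eigenvalue $1$ on $\Vb$; and surjections $\chi_{i,\nu}:(\ZZ/\ell_{i,\nu})^\times\to\ZZ/p^\nu$.
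\end{definition}

Let $m_\nu=\prod_i\ell_{i,\nu}$. The $\chi_{i,\nu}$ give a surjection $\Psi_\nu:G_\QQ\to\Delta_\nu=(\ZZ/p^\nu)^r$, which cuts out a field $F_\nu$. We identify $\Zp[\Delta_\nu]$ with the quotient of $\Zp[[X]]=\Zp[[X_1,\dots,X_r]]$ by the elements $(1+X_i)^{p^\nu}-1$. If $M$ is a finitely generated module over a coefficient ring, then by compactness any sequence $a_\nu\in M[\Delta_\nu]$ has a limit in $M[[X]]$. For example, for $v\in S$ the $\Psi_\nu$ have as limit an unramified character $\Psi:G_v\to\Zp[[X]]^\times$.

An \emph{extension} of $\fa$ is a system obtained by appending further primes. We denote its new variables by $Y$. The extension is \emph{split} if every prime which lies in $S$ or divides $m_\nu$ has trivial image in $(\ZZ/\ell)^\times\otimes\Zp$, for each new prime $\ell$ of index $\nu$.

\subsection{Cochains}

A \emph{lift} over a coefficient ring $B$ is a deformation $\bT$ of the $G_S$-module $\Vb$, with a $G_p$-stable direct summand $\bT^+$ lifting $\Vb{}^+$. Given a lift and a system, we put
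\[ \Omega=B[[X]],\qquad W=\bT\otimes_B\Omega,\qquad W^+=\bT^+\otimes_B\Omega,\qquad W^-=W/W^+. \]
Let $N$ be a finite $\Omega$-module. For large $\nu$ we let $G_{S\cup\{\ell\mid m_\nu\}}$ act on $W\otimes N$ through $\bT\otimes\Psi_\nu^{-1}$. We define $C(W\otimes N)$ to be the ultraproduct of the resulting complexes of continuous cochains. For finitely generated $N$ we take the inverse limit over its finite quotients.

Local complexes $C_v$ are defined in the same way, for $v\in S$ and for $v$ equal to one of the $r$ sequences $(\ell_{i,\nu})_\nu$. We put $C_c=\Cone(C\to\bigoplus_vC_v)[-1]$. These definitions apply also to $W^*(1)$ and $\Omega(1)$, with $\Psi_\nu^{-1}$ replaced by $\Psi_\nu$ and $1$ respectively, and to $W^\pm$ at $p$.

Let $\cG$ be the ultrapower of $G_\QQ$. By taking limits, $\cG$ acts on $W$, and an $i$-cochain defines a function $\cG^i\to W$. The cochain is determined by this function.

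\begin{proposition}\label{prop:patched}\
\begin{enumerate}[(a)]
\item The complexes above are perfect, and their formation commutes with base change. The Euler characteristics of $C(W)$ and $C_p(W^\pm)$ are $-2$, and that of $C_v(W)$ is $0$ for $v\ne p$.
\item For $v\in S$, the complex $C_v(W)$ computes the cohomology of $G_v$ on $\bT\otimes\Psi^{-1}$. At the auxiliary primes it is acyclic. Setting $Y=0$ in the complex $C(W)$ of an extension of $\fa$ gives that of $\fa$, up to quasi-isomorphism.
\item Cup product makes $C_c(W)[3]$ dual to $C(W^*(1))$.
\item For every quotient $\Omega'$ of $\Omega$, the map $H^2(C(\Omega'(1)))\to\bigoplus_vH^2(C_v(\Omega'(1)))$ is injective.
\end{enumerate}
\end{proposition}

\begin{proof}
For finite $N$, the character $\Psi_\nu$ acts trivially on the composition factors, and the number of primes dividing $m_\nu$ is fixed. So the cohomology groups of index $\nu$ have order bounded independently of $\nu$, and their ultraproducts are finite. Cohomology therefore commutes with the inverse limits in the definition.

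The functor $N\mapsto C^i(W\otimes N)$ is exact on finitely generated modules. Hence $C^i(W)$ is flat and $C(W\otimes N)=C(W)\otimes N$. Perfectness and base change now follow as they do for continuous cochains \cite[\S\S3.4, 4.2]{Nek06}.

The Euler characteristics, part (b) and part (c) can be checked over the residue field. There the first and last are Tate's formulae and Poitou--Tate duality. For (b), note that at an auxiliary prime $\ell$ both $R\Gamma(\QQ_\ell,\Vb)$ and $R\Gamma(\mathbf F_\ell,\Vb)$ vanish. Finally, (d) holds for finite coefficients because $\QQ$ has class number one, and it passes to the limit.
\end{proof}

Let $K_\nu$ be the field generated by all $p$-power roots of $1$, of the primes in $S$, and of the primes dividing $m_\nu$. Let $\cG_0\subset\cG$ be the set of $\sigma=(\sigma_\nu)$ such that, for almost all $\nu$, the element $\sigma_\nu$ fixes $K_\nu$ and acts on $\Vb$ as $\sigma_0$ does. It contains $\sigma_0$.

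\begin{lemma}\label{lem:cheb}
Let $\sigma\in\cG_0$, and let finitely many $1$-cochains for $\fa$ be given. There is a split extension of $\fa$ by one sequence of primes $\ell_\nu$, with Frobenius elements $\Frob=(\Frob_{\ell_\nu})\in\cG$, such that $\Frob$ and $\sigma$ act identically on $W$ and each given cochain takes the same value on both. The $\ell_\nu$ may be taken arbitrarily large.
\end{lemma}

\begin{proof}
For each $a$, represent the cochains modulo the $a$-th power of the maximal ideal by sequences of locally constant functions. Choose an open normal subgroup $J_\nu\subset G_{\QQ(\mu_{p^\nu})}$ such that the functions and Galois actions of index $\nu$, for $a\le\nu$, factor through $G_\QQ/J_\nu$.

Consider the real $p$-power roots of the primes used to define $K_\nu$. By Kummer theory they generate a field linearly disjoint from $\QQ(\mu_{p^\infty})$. So some $\tau_\nu\in J_\nu$ fixes these roots and acts non-trivially on $\mu_{p^\infty}$. Say that it fixes $\mu_{p^b}$ but not $\mu_{p^{b+1}}$. By Chebotarev's theorem, choose $\ell_\nu$ whose Frobenius agrees with $\sigma_\nu\tau_\nu$ modulo $J_\nu$, on $\mu_{p^{b+1}}$, and on the $p^b$-th roots of those primes. Then $p^b$ exactly divides $\ell_\nu-1$, and those primes are $p^b$-th powers modulo $\ell_\nu$.
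\end{proof}

\section{Generic twists}\label{sect:generic}

\subsection{Local conditions}

A \emph{Selmer structure} $\cP$ consists of morphisms of perfect complexes $C_v^+\to C_v(W)$, for $v\in S$. We write $C_v^-$ for their cones, and put
\[ \wC(\cP)=\Cone\Big(C(W)\to\bigoplus_{v\in S}C_v^-\Big)[-1],\qquad I(\cP)=\operatorname{Fitt}^0_\Omega\wH^2(\cP). \]
The \emph{rank} of $\cP$ is minus the Euler characteristic of $\wC(\cP)$. In a split extension the new characters are trivial on $G_v$ for $v\in S$. So $\cP$ defines a Selmer structure for the extension, by base change to $\Omega[[Y]]$.

\begin{definition}
Let $\fq$ be a prime of $\Omega$, and $K$ the fraction field of $\Omega/\fq$. We say $\cP$ is \emph{simple at $\fq$} if, for all $v\in S$, the cohomology of $C_v^+\otimes K$ lies in degrees $\le1$ and that of $C_v^-\otimes K$ lies in degrees $\ge1$. (Tensor products of complexes are derived.)
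\end{definition}

Two structures will be used constantly, and both have $C_p^+=C_p(W^+)$. The \emph{relaxed} structure has $C_v^+=C_v(W)$ for $v\ne p$, and is defined for any lift. The \emph{unramified} structure is defined when $\bT$ is an $\cO'$-lattice $T'$, and when $\bT$ is the cyclotomic deformation of $T'=T$ over $\Lambda_0$. For $v\ne p$ it has
\[ C_v^+=\big[\,T'^{I_v}\otimes\Omega\xrightarrow{\Frob_v-1}T'^{I_v}\otimes\Omega\,\big]. \]
Both structures have rank $0$. By (H1) and duality, the reductions of their Selmer complexes modulo the maximal ideal have cohomology only in degrees $1$ and $2$. So each Selmer complex is represented by a square matrix. We denote the determinants by $D^{\rel}$ and $D^{\ur}$. They are defined up to units, and they are compatible with specialisation of the coefficients and with setting $Y=0$.

Fix Frobenius lifts, and define
\[ h=\prod_{v\in S,\ v\ne p}\det\big(1-\Frob_v\mid W(-1)\big)\in\Omega. \]
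This element is unchanged by a split extension.

\begin{lemma}\label{lem:urrel}
Suppose that the unramified structure is defined and that $\Psi(\Frob_v)\ne1$ for all $v\in S$. Then $h$ is non-zero modulo the uniformiser, and $H^1(C_v^-)=0$ for $v\ne p$. Moreover $D^{\ur}\mid D^{\rel}$ in $\Omega$, and $D^{\rel}\mid hD^{\ur}$ in $\Omega[1/p]$.
\end{lemma}

\begin{proof}
For $v\ne p$, the complex $C_v^-$ is the map $\Frob_v-1$ on $H^1(I_v,T')\otimes\Omega$, placed in degrees $1$ and $2$. The reduction of $\Psi(\Frob_v)$ is transcendental over $k$. This gives the claim about $h$, and shows that $\Frob_v-1$ is injective. By multiplicativity of determinants, $D^{\rel}$ is $D^{\ur}$ times the characteristic series of the cokernels. After inverting $p$, the module $H^1(I_v,T')$ is a quotient of $T'(-1)$, so the product of these series divides $h$.
\end{proof}

\subsection{The first-order term}

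\begin{proposition}\label{prop:generic}
Let $\fq$ be a prime of $\Omega$ which does not contain all the $X_i$, and let $\cP$ be simple at $\fq$, of rank $e\in\{0,1\}$. There is a split extension of $\fa$ for which the ideal $I(\cP)K[[Y]]$ is non-zero and, if $e=1$, lies in no proper principal ideal. The same then holds for every larger split extension of $\fa$.
\end{proposition}

\begin{proof}
The last assertion follows by setting the extra variables to $0$.

Write $W_K=W\otimes K$. By (H1), this is an absolutely irreducible representation of $\cG$. Use the definition of $\wC(\cP)$, the triangle $C_c(W)\to\wC(\cP)\to\bigoplus C_v^+$, and Proposition \ref{prop:patched}(c). They show that $\wC(\cP)\otimes K$ has cohomology only in degrees $1$ and $2$. Its $H^1$ is the subspace $\mathcal X\subset H^1(C(W)\otimes K)$ cut out by the local conditions. The dual of its $H^2$ is the subspace $\mathcal Y\subset H^1(C(W^*(1))\otimes K)$ which annihilates the local conditions. We have $\dim\mathcal X-\dim\mathcal Y=e$.

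Lift $\mathcal X$ and $\mathcal Y$ linearly to spaces of cocycles. For $x\in\mathcal X$ and $y\in\mathcal Y$, the class of $x\cup y$ is locally trivial everywhere. By Proposition \ref{prop:patched}(d), $x\cup y=d\phi$ for a cochain $\phi=\phi_{x,y}$, which we choose to depend bilinearly on $(x,y)$. For $\sigma\in\cG_0$, define a bilinear form
\[ B_\sigma(x,y)=\phi_{x,y}(\sigma)-\big\langle(\sigma-1)^{-1}x(\sigma),\,y(\sigma)\big\rangle. \]

\emph{(i) Each $B_\sigma$ is a first-order term.} Apply Lemma \ref{lem:cheb} to $\sigma$, to bases of $\mathcal X$ and $\mathcal Y$, and to the corresponding $\phi$, after clearing denominators. Let $\ell$ be the new sequence of primes, and $\chi$ the limit of the new characters.

The coefficient of $Y$ in the differential of the minimal Selmer complex over $K[[Y]]$ is the connecting map for $W_K[Y]/(Y^2)$. The character $\chi$ vanishes at $S$ and at the old primes. So, up to sign, this map sends $x$ to the compactly supported class given by $\chi\cup x$, with the zero trivialisation at those places.

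At $\ell$ we have $x=dw$ with $w=(\Frob-1)^{-1}x(\Frob)$. So $\chi\cup x$ is trivialised there by $-\chi\cup w$, and the choice does not matter because the local complex is acyclic. Now take the cup product with $y$, and use $\chi\cup x\cup y=-d(\chi\cup\phi)$. The pairing with $y$ reduces to the single local term
\[ \pm\operatorname{inv}_\ell\big(\chi\cup(\phi-w\cup y)\big). \]
Here $\phi-w\cup y$ is an unramified cocycle, and $\chi$ is totally ramified. So the invariant is a unit times the value of that cocycle at $\Frob$, which is $B_\sigma(x,y)$.

\emph{(ii) For non-zero $x\in\mathcal X\otimes\overline K$ and $y\in\mathcal Y\otimes\overline K$, some $B_\sigma(x,y)$ is non-zero.} Let $\mathcal N\subset\cG$ be the group of $u$ which act trivially on $W_K$ and whose components $u_\nu$ fix $\mu_{p^\infty}$. Choose $i$ with $X_i\notin\fq$. Inertia elements at the primes $\ell_{i,\nu}$ give an element $g\in\cG$ which is central in $\cG/\mathcal N$. We can arrange that it acts on $W_K$ as the scalar $c=1+X_i$, and on $W_K^*(1)$ as $c^{-1}$. Since $p$ is odd, $c^2\ne1$ in $K$.

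It follows that $H^1(\cG/\mathcal N,-)$ vanishes on both modules. So $x$ and $y$ restrict to non-zero homomorphisms on $\mathcal N$. By irreducibility, their images span $W_{\overline K}$ and its dual. We claim that the function
\[ \omega(u,u')=\langle x(u'),y(u)\rangle-\langle x(u),y(u')\rangle \]
is not identically zero on $\mathcal N\times\mathcal N$. Indeed, replacing $u$ by $gug^{-1}$ multiplies its two terms by $c^{-1}$ and $c$. So if $\omega$ vanished, each term would vanish separately, which is absurd.

Choose $u,u'$ with $\omega(u,u')\ne0$, and let $z$ be their commutator. Then $x(z)=y(z)=0$. The relation $d\phi=x\cup y$ gives $\phi(z)=\omega(u,u')$ and $\phi(z\sigma_0)=\phi(z)+\phi(\sigma_0)$. Since $K_\nu$ is abelian over $\QQ(\mu_{p^\infty})$, we have $z\sigma_0\in\cG_0$. Finally
\[ B_{z\sigma_0}(x,y)-B_{\sigma_0}(x,y)=\omega(u,u')\ne0. \]

\emph{(iii) Conclusion.} Put $b=\dim\mathcal Y$. If $b=0$ the ideal is the unit ideal, so suppose $b>0$. Choose $\sigma_1,\dots,\sigma_s$ whose forms span all the $B_\sigma$, and append one sequence of primes for each. The minimal complex over $K[[Y]]$ is then given by a $b\times(b+e)$ matrix with zero constant term. Its linear term is $B(Y)=\sum u_iY_iB_{\sigma_i}$, with $u_i\in K^\times$.

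By (ii), for every $y\ne0$ the map $\overline K{}^s\to(\mathcal X\otimes\overline K)^*$ given by $Y\mapsto B(Y)(-,y)$ is surjective. That is, $B(Y)$ is $1$-generic in the sense of \cite{Eis88}. The pairs $(Y,[y])$ with $B(Y)(-,y)=0$ therefore form a variety of dimension $(s-b-e)+(b-1)$. Hence the maximal minors of $B(Y)$ vanish together only in codimension at least $e+1$. So they are not all zero, and for $e=1$ they have no common factor.

The non-zero ones are initial forms of generators of $I(\cP)K[[Y]]$. The initial form of any common divisor of those generators divides them all, and the proposition follows.
\end{proof}

\begin{definition}
A system is \emph{good} if its rank is at least $2$, if $\Psi(\Frob_v)\ne1$ for all $v\in S$, and if the series $D^{\rel}\in k[[X]]$ for the lift $\Vb$ is non-zero.
\end{definition}

\begin{corollary}\label{cor:good}
Every system has a good extension, and every extension of a good system is good.
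\end{corollary}

\begin{proof}
The second claim is clear. The Galois group of $\QQ(\mu_{p^\infty},S^{1/p^\infty})$ over $\QQ(\mu_{p^\infty})$ is $\Zp^S$. So there is a $\tau\in G_{\QQ(\mu_{p^\infty})}$, trivial on $\Vb$, whose image in $\Zp^S$ has no zero coordinate. Append two sequences of primes whose Frobenius is $\sigma_0\tau$ on $\QQ(\Vb,\mu_{p^\nu},S^{1/p^\nu})$. For $v\in S$, the new characters take values at $v$ of bounded valuation, so $\Psi(\Frob_v)\ne1$.

Now take $B=k$ and $\fq=0$. Then $\Psi(\Frob_v)$ is transcendental over $k$, so the groups $H^0$ and $H^2$ of $G_v$ vanish on $W_K$, and on $W_K^\pm$ if $v=p$. The relaxed structure is therefore simple at $\fq$, and Proposition \ref{prop:generic} applies.
\end{proof}

\subsection{A criterion for divisibility}

The following result takes the place of Kolyvagin's descent. We write $\loc^-$ for the map $H^1(C(W))\to H^1(C_p(W^-))$.

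\begin{proposition}\label{prop:criterion}
Let $\fa$ be good, and let $T'$ be a lift over $\cO'$ such that $T'^-$ and $(T'^+)^*(1)$ have no non-zero $I_p$-invariants. Let $E\in\Omega$, and let $\xi\in H^1(C_p(W^-))[1/p]$ be non-zero. Suppose that for every split extension of $\fa$ there are $\widetilde E\in\Omega[[Y]]$ and a class $z\in H^1(C(W[[Y]]))[1/p]$ such that
\[ \widetilde E|_{Y=0}\in\Omega^\times E\qquad\text{and}\qquad\loc^-z=\widetilde E\,\xi. \]
Then $D^{\ur}$ divides $E$ in $\Omega[1/p]$.
\end{proposition}

\begin{proof}
Let $\fq=(\pi)$ be a prime of height one not containing $p$. The hypothesis on inertia gives $H^0(G_p,W_K^-)=H^2(G_p,W_K^+)=0$. So the unramified structure $\cP$ is simple at $\fq$, and $H^1(C_p(W^-))_\fq$ is free. Up to a unit of $\Omega_\fq$, we can write $\xi=\pi^a\xi_0$ with $\xi_0\in H^1(C_p(W^-))$ having non-zero image in $H^1(G_p,W_K^-)$.

Let $\cP'$ be the structure obtained from $\cP$ by replacing $C_p^-$ with the cone of $\xi_0:\Omega[-1]\to C_p(W^-)$. It has rank $1$ and is simple at $\fq$. Choose a split extension as in Proposition \ref{prop:generic} for both $\cP$ and $\cP'$, and let $\mathcal A$ be the localisation of $\Omega[[Y]]$ at $(\fq,Y)$. This is a regular local ring.

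Over $\mathcal A$, let $\wH^2(\cP)$ be presented by the square matrix $M$, with determinant $\widetilde D$. Let the vector $b$ represent the image of $\xi_0$ in $\wH^2(\cP)$. Then $(M\mid b)$ presents $\wH^2(\cP')$. We have $H^1(C_v^-)=0$ for $v\ne p$, so the existence of $z$ shows that $\pi^a\widetilde Eb$ lies in the image of $M$. By Cramer's rule,
\[ \pi^a\widetilde E\cdot I(\cP')\subset\widetilde D\,\mathcal A. \]
By our choice of extension, no prime element of $\mathcal A$ divides all of $I(\cP')$, and $\pi$ does not divide $\widetilde D$. Hence $\widetilde D\mid\widetilde E$ in $\mathcal A$. Setting $Y=0$ gives $D^{\ur}\mid E$ in $\Omega_\fq$.
\end{proof}

\section{The universal determinant}

\begin{lemma}\label{lem:R}
There is a lift $\bT_R$ over a coefficient ring $R$ with the following properties.
\begin{enumerate}[(a)]
\item $R$ is topologically generated over $\cO$ by the traces of $\Frob_v$ for $v\notin S$.
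\item The cyclotomic deformation of $T$ is induced by a map $R\to\Lambda_0$.
\item Let $\bT$ be a deformation of $\Vb$ to a reduced, finite flat local $\cO$-algebra $B$ with residue field $k$. Suppose that for every map $B\to\cO'$, the module $\bT\otimes\cO'$ has a $G_p$-stable direct summand of rank $2$ whose determinant reduces to $\det\Vb{}^+$ on $I_p$. Then $\bT$ is induced by a map $R\to B$, and these summands are the specialisations of $\bT_R^+$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\theta_1,\theta_2$ be the characters of $I_p$ in $\Vb{}^+\otimes\bar k$, and let $\theta_3,\theta_4$ be those in the quotient. By (H3), $\{1,2\}$ is the only pair $\{a,b\}$ with $\theta_a\theta_b=\theta_1\theta_2$. In particular $\Vb{}^+$ and $\Vb/\Vb{}^+$ have no common composition factor for $I_p$. Idempotents lift along surjections of profinite rings. So there is an idempotent $\varepsilon\in\cO[[I_p]]$ acting as $1$ on the composition factors of $\Vb{}^+$ and as $0$ on the others.

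Let $R$ be the largest quotient of the universal deformation ring of $\Vb$ over which $(1-\varepsilon)g\varepsilon$ acts as zero for all $g\in G_p$. Put $\bT_R^+=\varepsilon\bT_R$. Part (a) follows from (H1) and \cite{Car94}.

In (b) and (c), the given summand has the same inertial composition factors as $\Vb{}^+$. So $\varepsilon$ acts as $1$ on it and as $0$ on the quotient, and the summand is the image of $\varepsilon$. This proves (b). It also proves (c), since $B$ embeds in a product of rings $\cO'$.
\end{proof}

Let $\fa$ be good. Then $D^{\rel}\in R[[X]]$ is non-zero modulo the maximal ideal of $R$. After a substitution $X_i\mapsto X_i+X_r^{a_i}$ for $i<r$, it becomes a unit times a distinguished polynomial in $X_r$, of degree $s$ say. Weierstrass division gives, for each finitely generated $R$-module $M$, a \emph{remainder map}
\begin{equation}\label{eq:rem}
\rem:M[[X]]\longrightarrow M[[X_1,\dots,X_{r-1}]]^{\oplus s},\qquad\ker(\rem)=D^{\rel}\cdot M[[X]].
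\end{equation}
It commutes with $R$-linear maps in $M$. The same holds when $M$ is a coefficient ring over $R$.

\mychapter{Step 2: Eisenstein classes in coherent cohomology}

\section{Higher Hida theory and $p$-adic $L$-functions}\label{sect:recall}

This section recalls known results. We allow any weight $\br=(r_1,r_2)$ with $r_1\ge r_2\ge-1$, and put $(k_1,k_2)=(r_1+3,1-r_2)$.

\subsection{The Hida modules}

Let $U\subset G(\Af^p)$ be a sufficiently small tame level. Let $\fX$ be the $p$-adic completion of the multiplicative locus in a toroidal compactification of the Siegel threefold of level $U\Kl(p)$. Let $\fF_\br$ be the sheaf of functions of weight $k_1-k_2$ on the Klingen Igusa tower, tensored with $(\det\omega)^{k_2}$ and with the ideal of the boundary. Let $e_{\Kl}$ be the ordinary projector of the Klingen Hecke operator, and put
\[ M_\br=e_{\Kl}H^1(\fX,\fF_\br)\otimes\cO. \]
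Hecke operators away from $p$ are normalised as in \cite{LZ26}.

\begin{theorem}[Pilloni]\label{thm:hida}
The complex $e_{\Kl}R\Gamma(\fX,\fF_\br)$ is perfect of amplitude $[0,1]$. After inverting $p$, the module $M_\br$ is the ordinary part of the classical cuspidal coherent $H^1$ of weight $(k_1,k_2)$ and level $U\Kl(p)$.
\end{theorem}

For $r_2\ge1$ this is \cite[Theorem 3.6]{LPSZ21}. For $r_2=-1$ see \cite[Theorem 1.1]{Pil20} and \cite[\S6.6]{BCGP21}. For $r_2=0$ our reference is the proof of \cite[Proposition 3.3.3]{LZ21}, which quotes a communication of Pilloni. We use that case only when $\Pi$ itself has $r_2=0$.

Let $\eta$ be an ordinary class in the Serre dual $H^2$, belonging to a cuspidal representation of general type which is unramified and Klingen-ordinary at $p$. It defines a Hecke eigenfunctional $\lambda_\eta$ on $M_\br$. We call $\eta$ \emph{integral} if $\lambda_\eta$ takes integral values. This can always be achieved by scaling.

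\subsection{Eisenstein classes}

A \emph{test datum} of level $U$ is a finite formal sum of pairs $(g,\Phi)$. Here $g\in G(\Af^p)$, and $\Phi$ is a Schwartz function on $(\Af^p)^2\times(\Af^p)^2$ invariant under $U_g=H(\Af^p)\cap gUg^{-1}$. The datum is \emph{integral} if each $\Phi$ takes values in $\cO$.

For a Schwartz function $\Phi_1$ on $(\Af^p)^2$, let $\Phi_1'$ be its Fourier transform in the second variable. There is a family $\cE^{\Phi_1}(\kappa_1,\kappa_2)$ of $p$-adic cusp forms \cite[Theorem 7.6]{LPSZ21} with $q$-expansion
\begin{equation}\label{eq:qexp}
\sum_{u,v\in\ZZ_{(p)}^\times,\ uv>0}\operatorname{sgn}(u)\,u^{\kappa_1}v^{\kappa_2}\,\Phi_1'(u,v)\,q^{uv}.
\end{equation}
For $\Phi=\Phi_1\otimes\Phi_2$, put $\cE^\Phi=\cE^{\Phi_1}(d-\bj,0)\boxtimes\cE^{\Phi_2}(0,\bj)$, and extend by linearity. By the $q$-expansion principle, $\cE^\Phi$ is integral when $\Phi$ is.

The twisted embedding of \cite[\S4]{LPSZ21}, followed by translation by $g$, gives a proper map $\iota_g$ to $\fX$ from a smooth compactification of the multiplicative locus for $H$, of tame level $U_g$. The pushforward $\iota_{g,*}$ is obtained by tensoring the Grothendieck trace of this map with $\fF_\br$. For an integral test datum $\ft=\sum(g,\Phi)$, we define
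\[ \cE_\br(\ft)=\sum e_{\Kl}\,\iota_{g,*}\cE^\Phi\in M_\br\otimes\Lambda,\qquad\cL_\eta(\ft)=\lambda_\eta(\cE_\br(\ft)). \]

We use the following results of \cite[\S\S8--10]{LPSZ21}. See also \cite[\S2 and Theorem 6.2.5]{LZ24}, and \cite[\S3]{LZ21} for $r_2\le0$.

\begin{theorem}\label{thm:periods}
Let $\eta$ belong to the representation $\Pi'$. Let $0\le j\le d$, and let $\rho$ have finite order.
\begin{enumerate}[(a)]
\item The value of $\cL_\eta(g,\Phi)$ at $j+\rho$ is $\vol(U_g)^{-1}Z(g\eta,\Phi)$. Here $Z$ is a bilinear form, given by integrating a form in $\Pi'$ over $H$ against two Eisenstein series. It transforms under $H(\Af^p)$ by an unramified character of the determinant, whose value at a prime $\ell$ has the form $\ell^a(\ell^j\rho(\ell))^{\pm1}$, with $a\in\ZZ$ and the sign depending only on the weight.
\item The integral unfolds to the Whittaker model, so $Z=0$ unless $\Pi'$ is globally generic. Suppose that the scalars of the two factors $\GL_2$ act on $\Phi$ through the inverses of Dirichlet characters $\chi_1,\chi_2$, whose product is the central character. Then the integral is a product of local zeta integrals. As the data away from $p$ vary, these generate the ideal of the corresponding Euler factors of
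\[ L(\Pi'\otimes\rho^{-1},\tfrac{1-d}2+j)\cdot L(\Pi'\otimes\chi_2^{-1},\tfrac{1-d}2). \]
The local integral at $p$ is a non-zero multiple of its Euler factor. So is the integral at $\infty$, provided $(-1)^j\rho(-1)=-\chi_2(-1)$.
\item Fix $\chi_2$, unramified at $p$, such that the completed $L$-function of $\Pi\otimes\chi_2^{-1}$ is non-zero at $\frac{1-d}2$. On the components of sign $-\chi_2(-1)$, the measure $\cL_p(\Pi)$ is a $\Lambda[1/p]$-linear combination of measures $\cL_\eta(\ft)$. Its value at $j+\rho$ is a non-zero multiple of $L(\Pi\otimes\rho^{-1},\frac{1-d}2+j)$.
\end{enumerate}
\end{theorem}

\begin{remark}\label{rem:chi2}
There are infinitely many $\chi_2$ of each sign as in (c). For $d\ge1$ this follows from the functional equation and \cite{JS76}. For $d=0$ it is the theorem of Radziwi\l\l\ and Yang \cite[Theorem 1]{RY23}.
\end{remark}

\section{Test data at the auxiliary primes}

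\subsection{A local lemma}

We need a weak form of the tame norm relations of \cite{LSZ22}. The proof below counts fixed points, in the manner of the Brauer homomorphism of \cite{TV16}; compare also \cite{CFL24}.

Let $\ell\equiv1\bmod p^\nu$. Identify $G(\QQ_\ell)/G(\ZZ_\ell)$ with the set of lattices $\LL$ in $\QQ_\ell^4=V_1\oplus V_2$ which are self-dual up to a scalar. Here $V_1,V_2$ are the two planes preserved by $H$. Call $\LL$ \emph{split} if it is the sum of its intersections with $V_1$ and $V_2$. The split lattices form one $H(\QQ_\ell)$-orbit. Define an $H(\QQ_\ell)$-invariant function by
\[ f_0(\LL,v)=\begin{cases}1&\text{if $\LL$ is split and $v\in\LL$},\\0&\text{otherwise.}\end{cases} \]
Let $\mathsf T,\mathsf R,\mathsf S$ be the Hecke operators which sum over sublattices of $\LL$ with elementary divisors $(1,1,\ell,\ell)$, $(1,\ell,\ell,\ell^2)$ and $(\ell,\ell,\ell,\ell)$ respectively. Put
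\[ \mathsf P=(1+\mathsf S)^2-(1+\mathsf S)\mathsf T+\mathsf R,\qquad f_1=\mathsf Pf_0. \]

\begin{lemma}\label{lem:brauer}
Let $J\subset H(\QQ_\ell)$ be the stabiliser of $\LL$, and let $J^1$ be the kernel of the map $J\to(\ZZ/\ell)^\times\otimes\ZZ/p^\nu$ given by $\mu$. Then $f_1(\LL,-)$ is the trace from $J^1$ to $J$ of a $J^1$-invariant Schwartz function with values in $\ZZ_{(p)}$. This function may be taken to be invariant under the prime-to-$p$ part of the group $\ZZ_\ell^\times\times\ZZ_\ell^\times$ of scalars.
\end{lemma}

\begin{proof}
We first prove the following claim: if $t\in J$ has finite $p$-power order and fixes $v=(v_1,v_2)$, and $\zeta=\mu(t)$ has order $p^a$, then $p^a$ divides $f_1(\LL,v)$.

We may suppose that $a>0$, and that $t$ has the eigenvalues $1,\zeta$ on each $V_i$. The second condition is automatic if both $v_i$ are non-zero. Suppose instead that $v_1=0$, say. Let $\LL_i$ be the projection of $\LL$ to $V_i$. Then $\LL$ is the graph of an isomorphism $\LL_1/\ell^c\cong\LL_2/\ell^c$, for some $c\ge0$. Choose bases of $\LL_1$ and $\LL_2$ which correspond under it, with $v_2$ a multiple of the first basis vector of $\LL_2$. Then replace $t$ by the element which is $\operatorname{diag}(1,\zeta)$ in both bases.

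The fixed space $P$ of $t$ is a Lagrangian containing $v$, and is the sum of a line in $V_1$ and a line in $V_2$. A lattice $\LL'$ is fixed by a non-trivial power of $t$ if and only if it is the sum of its intersections with the two eigenspaces. The other lattices lie in orbits of size $p^a$. So modulo $p^a$, only the $t$-fixed lattices contribute to $f_1(\LL,v)$.

A fixed lattice $\LL'$ is determined by its scale and by $N'=\LL'\cap P$. We have $f_0(\LL',v)=f(N')$, where $f(N')$ is $1$ if $N'$ is split and contains $v$, and $0$ otherwise. Let $\mathsf t$ be the sum over sublattices of index $\ell$ in a lattice of $P$, and let $\mathsf s$ be scaling by $\ell$. If $\LL'$ has scale $\ell^c$ relative to $\LL$, and $N'$ has elementary divisors $(\ell^i,\ell^{i'})$ in $\LL\cap P$, then those of $\LL'$ are $(\ell^i,\ell^{i'},\ell^{c-i},\ell^{c-i'})$. So $\mathsf T,\mathsf R,\mathsf S$ act on $f$ through $1+\mathsf t+\mathsf s$, $\mathsf t+\mathsf t\mathsf s$ and $\mathsf s$. The claim follows from the identity
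\[ (1+\mathsf s)^2-(1+\mathsf s)(1+\mathsf t+\mathsf s)+\mathsf t+\mathsf t\mathsf s=0. \]

Now choose $b$ such that $f_1(\LL,-)$ is constant on cosets of $\ell^b\LL$. Let $J_c$ be the stabiliser of such a coset $c$. The cyclic group $J_c/(J_c\cap J^1)$ is generated by an element $t\in J_c$ of finite $p$-power order, because $J$ has an open pro-$\ell$ subgroup. By averaging, $t$ fixes a point of $c$. So $n_c=[J_c:J_c\cap J^1]$ divides $f_1(\LL,c)$.

Take one coset $c$ in each $J$-orbit, multiply the characteristic function of $J^1c$ by $f_1(\LL,c)/n_c$, and sum. The trace of the result is $f_1(\LL,-)$. The scalars commute with $H$ and preserve $f_1$, so we may average over their prime-to-$p$ part.
\end{proof}

\subsection{The series $E(X)$}\label{sect:E}

Fix a tame level $U$ and an integral test datum $\ft$. We suppose $S$ is large enough that both are spherical outside $S$. Let $\fa$ be a system, and let $U_\nu\subset U$ be the kernel of the map to $\Delta_\nu$ given by $\mu$. The Shimura variety of tame level $U_\nu$ is the base change to $F_\nu$ of that of tame level $U$.

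For $\ell\mid m_\nu$, the function $f_1$ is supported on finitely many $H(\QQ_\ell)$-orbits of lattices. Choose representatives $g$ of these with unit multiplier, and attach to each the Schwartz function of Lemma \ref{lem:brauer}. Tensoring these local data with $\ft$, we obtain an integral test datum $\ft_\nu$ of level $U_\nu$.

The extension $F_\nu/\QQ$ is unramified at $p$, and $\cO_{F_\nu}\otimes\Zp$ is free over $\Zp[\Delta_\nu]$. A generator is $\theta_\nu$, the product over $\ell\mid m_\nu$ of the Gaussian periods $-\operatorname{Tr}(\zeta_\ell)$, each of which has trace $1$. So we may write
\[ \cE_\br(\ft_\nu)=E_{\br,\nu}\cdot\theta_\nu,\qquad E_{\br,\nu}\in(M_\br\otimes\Lambda)[\Delta_\nu]. \]
Let $E_\br^\fa\in(M_\br\otimes\Lambda)[[X]]$ be the limit of the $E_{\br,\nu}$. For the empty system this is $\cE_\br(\ft)$.

\begin{proposition}\label{prop:norm}
Let $\eta$ be an integral class belonging to a representation whose residual Galois representation is $\Vb_\Pi$. If $\fa'$ is an extension of $\fa$, then $\lambda_\eta(E_\br^{\fa'})|_{Y=0}$ is a unit times $\lambda_\eta(E_\br^\fa)$.
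\end{proposition}

\begin{proof}
It suffices to treat one new prime $\ell$ at one index $\nu$. Setting $Y=0$ amounts to pushing forward to level $U_\nu$. This replaces each local Schwartz function at $\ell$ by its trace, which is $f_1(g,-)$.

Specialise at a character $\psi$ of $\Delta_\nu$ and at a finite-order character $\rho$ of $\Zp^\times$. Theorem \ref{thm:periods}(a), applied to the twist by $\psi$, gives a form $Z$. After an unramified twist of the representation at $\ell$, this form is invariant under $H(\QQ_\ell)$. Give $H(\ZZ_\ell)$ volume $1$. Suppose that a function $f(g,v)$ is the integral over $H(\QQ_\ell)$ of the translates of a compactly supported function $f^\flat$. Unfolding gives
\[ \sum_{g\in H(\QQ_\ell)\backslash G(\QQ_\ell)/G(\ZZ_\ell)}\frac{Z(g\eta,f(g,-))}{\vol\big(H(\QQ_\ell)\cap gG(\ZZ_\ell)g^{-1}\big)}=\sum_{g\in G(\QQ_\ell)/G(\ZZ_\ell)}Z(g\eta,f^\flat(g,-)). \]
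For $f=f_0$ we can take $f^\flat$ to be the characteristic function of $G(\ZZ_\ell)\times\ZZ_\ell^4$, and for $f=f_1$ its image under $\mathsf P$. So replacing $f_0$ by $f_1$ multiplies the value by the eigenvalue of the transpose of $\mathsf P$. This transpose is $\mathsf S^{-2}\mathsf P$.

As $\psi$ and $\rho$ vary, these eigenvalues are the specialisations of a single element of $\Lambda[\Delta_\nu]$, with coefficients extended to the field of $\eta$. All the twists involved are trivial modulo its maximal ideal, because $\ell\equiv1\bmod p$. The Hecke polynomial at $\ell$ is
\[ 1-\mathsf Tx+\ell\big(\mathsf R+(\ell^2+1)\mathsf S\big)x^2-\ell^3\mathsf T\mathsf Sx^3+\ell^6\mathsf S^2x^4, \]
and its value at $x=1$ is congruent to $\mathsf P$. So our element reduces to a non-zero multiple of $\det(1-\Frob_\ell\mid\Vb)$, and is a unit.
\end{proof}

\section{A congruence}

From now on $\br$ is the weight of $\Pi$.

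\begin{proposition}\label{prop:hasse}
Let $j\in\ZZ$ and $n\ge1$. There are a weight $\br'$ and an integer $j'$, congruent to $\br$ and $j$ modulo $2(p-1)p^n$, with the following properties.
\begin{enumerate}[(a)]
\item We have $r_1'-r_2'\ge3$, and the integer $q=j'+1+r_2'$ satisfies $0<q<r_2'$.
\item The module $M_{\br'}$ is torsion-free.
\item There is a map $M_{\br'}\to M_\br/p^n$, commuting with the Hecke operators outside $S$, which sends $E_{\br'}^\fa(j')$ to $E_\br^\fa(j)$ for every system $\fa$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $a$ be a large multiple of $2(p-1)p^n$, and put $\br'=(r_1+2a,r_2+a)$. We can then choose $j'$ as in (a). We have $k_2'=k_2-a$, and the weights $k_1'-k_2'$ and $k_1-k_2$ give the same character of $\Zp^\times$ modulo $p^n$. The power $\Ha^a$ of the Hasse invariant lifts canonically modulo $p^n$. Multiplication by it gives a map of sheaves
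\[ \Ha^a:\fF_{\br'}/p^n\longrightarrow\fF_\br/p^n. \]

The Hasse invariant is preserved by prime-to-$p$ quasi-isogenies. The factors which normalise the action of $G(\Af^p)$ are integer powers of $p$-adic units, and their exponents in the two weights are congruent modulo $(p-1)p^n$. So $\Ha^a$ commutes with the Hecke operators away from $p$.

The Klingen operator is built from three things: an isomorphism of Igusa towers; a normalised trace, which does not depend on the weight; and the $k_2$-th power of the isomorphism $p^{-1}\varphi^*$ on $\det\omega$, where $\varphi$ is the universal isogeny. Over the ordinary locus, $\Ha$ is the $(p-1)$-st power of any $\Zp$-basis of the determinant of the character lattice of the formal group. The map $p^{-1}\varphi^*$ takes such a basis to another. So it preserves $\Ha$ over the ordinary locus, and hence everywhere by density. Thus $\Ha^a$ commutes with $e_{\Kl}$. By Theorem \ref{thm:hida} we have $e_{\Kl}H^1(\fX,\fF_\br/p^n)\otimes\cO=M_\br/p^n$, so we obtain a Hecke-equivariant map $M_{\br'}\to M_\br/p^n$.

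By its construction, $\iota_{g,*}$ commutes with multiplication by $\Ha^a$. The pullback of $\Ha$ to the Igusa tower for $H$ is the product of the Hasse invariants of the two elliptic curves, which is the function $1$. By \eqref{eq:qexp}, the forms $\cE^\Phi$ for $(\br',j')$ and for $(\br,j)$ agree modulo $p^n$ as functions on that tower, for every integral $\Phi$. Applying this at the levels $U_\nu$ gives (c).

For (b), note that $M_{\br'}[p]$ is a quotient of $e_{\Kl}H^0(\fX,\fF_{\br'}/p)\otimes\cO$. As $a$ grows, multiplication by $\Ha^a$ identifies these spaces with a decreasing chain of subspaces of the corresponding space in weight $\br$, which is finite-dimensional. A section in their intersection is defined on some finite layer of the tower, and vanishes to infinite order along the locus of $p$-rank one. This locus meets every component of that layer, by the irreducibility of the Igusa tower \cite[\S V.7]{FC90}. So the intersection is zero, and the spaces vanish for large $a$. (Compare \cite[Theorem 3.6]{LPSZ21}.)
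\end{proof}

\mychapter{Step 3: The divisibility in regular weight}

\section{Consequences of the regulator formula}

In this section $j\equiv j_0\bmod(p-1)$, and $(\br',j',q)$ is as in Proposition \ref{prop:hasse}. Let $M'$ be the localisation of $M_{\br'}$ at the maximal ideal of the spherical Hecke algebra outside $S$ determined by $\Vb_\Pi$. Let $E'^{\,\fa}\in M'[[X]]$ be the image of $E_{\br'}^\fa(j')$.

\subsection{The eigenforms in $M'$}

\begin{lemma}\label{lem:M}
The space $M'[1/p]$ is a semisimple Hecke module. Every representation $\Pi'$ contributing to it is cuspidal of general type, and is unramified and Klingen-ordinary at $p$. Moreover $M'$ is an $R$-module, and $R$ acts on the $\Pi'$-part through the point given by $V'=V_{\Pi'}^*(-q)$, with $V'^+$ the annihilator of $V_{\Pi'}^\circ$.
\end{lemma}

\begin{proof}
By Theorem \ref{thm:hida}, $M'[1/p]$ is a summand of a graded piece of the Hodge filtration on compactly supported de Rham cohomology in degree $3$. The eigensystems of the boundary cohomology have reducible Galois representations, and so do the discrete representations which are not of general type. By (H1), only cuspidal representations of general type contribute, and the Hecke action is semisimple.

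Suppose $\Pi'_p$ has an ordinary $\Kl(p)$-invariant vector. Then it is a constituent of the induction, from the Klingen parabolic, of an irreducible spherical representation of the Levi subgroup. The two Hecke operators at $p$ have the eigenvalues $\alpha+\beta$ and $\alpha\beta/p^{r_2'+1}$ on this vector. The first is integral and the second is a unit; compare \cite[Proposition 3.2]{LPSZ21}. So $\alpha$ and $\beta$ have valuation at most $r_2'+1$, while $\gamma$ and $\delta$ have valuation at least $r_1'+2$. The gap is at least $4$, so the induced representation is irreducible \cite{ST93}. Hence $\Pi'_p$ is unramified.

The image $B$ of the Hecke algebra in $\End M'$ is reduced and finite flat over $\cO$. If $M'\ne0$, then by (H1) and \cite{Car94} the representations $V'$ come from a deformation of $\Vb$ to $B$. Since $\br'\equiv\br$ and $q\equiv j_0+1+r_2$ modulo $p-1$, Lemma \ref{lem:R}(c) gives a map $R\to B$.
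\end{proof}

\subsection{The regulator formula}

We quote the main theorem of \cite{LZ26} in the explicit form of \S6.7 of that paper, taking the parameter called $r$ there to be $0$. Let $\mathrm{Eis}_\Phi$ be the \'etale Eisenstein class for $H$ of weights $(r_1'-q,r_2'-q)$, attached to the product of $\Phi$ with the fixed Schwartz function $\underline\Phi_{\Kl}$ at $p$ used there. Let $\operatorname{AJ}$ be the Abel--Jacobi map projected to $\Pi'$. Let $\eta_{\dR}$ be the lift of $\eta$ to the line $\operatorname{Fil}^1\mathbf D_{\mathrm{cris}}(V_{\Pi'}^\circ)$.

\begin{theorem}[{Loeffler--Zerbes, \cite[Theorem A]{LZ26}}]\label{thm:LZ}
Let $\Pi'$ be globally generic, of general type and of weight $\br'$, with $r_1'-r_2'\ge3$. Suppose it is unramified and Klingen-ordinary at $p$. For every tame level $U$, every $\Phi$ invariant under $H(\Af^p)\cap U$, and every ordinary class $\eta$ of level $U\Kl(p)$ belonging to $\Pi'$, we have
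\[ \big\langle\log\operatorname{AJ}(\iota_{1,*}\mathrm{Eis}_\Phi),\,\eta_{\dR}\big\rangle=\frac{(-2)^q(-1)^{r_2'-q+1}(r_2'-q)!}{(1-\gamma p^{-1-q})(1-\delta p^{-1-q})}\cdot\cL_\eta(1,\Phi)(q-1-r_2'). \]
\end{theorem}

Applied at the level $gUg^{-1}$, this gives the same formula for any pair $(g,\Phi)$.

\begin{proposition}\label{prop:regular}
Let $\eta'$ be an integral class, defined over $L'$, belonging to a representation $\Pi'$ which contributes to $M'$. For every good system $\fa$, the series $D^{\rel}$ for $V'$ divides $h\cdot\lambda_{\eta'}(E'^{\,\fa})$ in $\cO'[[X]][1/p]$.
\end{proposition}

\begin{proof}
If $\Pi'$ is not globally generic, then neither are its twists. In that case $\lambda_{\eta'}(E_{\br',\nu})$ vanishes at all finite-order characters, by Theorem \ref{thm:periods}(b), and so it is zero. We therefore suppose that $\Pi'$ is generic.

By Lemma \ref{lem:urrel}, it is enough to check the hypotheses of Proposition \ref{prop:criterion} for the lattice $T'\subset V'$ given by $R\to\cO'$. The Hodge--Tate weights of $V'^-$ are $-q<0$ and $r_2'+1-q>0$. Those of $V'^+$ are at least $2$. So the condition on inertia holds, and the tangent space of $V'^-$ is the line dual to $\eta'_{\dR}$. In what follows we work with an arbitrary system, and ``bounded'' means bounded independently of $\nu$.

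\emph{(i) Global classes.} The classes $\mathrm{Eis}_\Phi$ have bounded denominators at level $U_g$, as $(g,\Phi)$ runs over integral pairs. To see this, write $\Phi$ as an integral combination of traces, from their stabilisers, of characteristic functions of cosets of a $U_g$-stable product of lattices. Each such function is a product $\Phi_1\otimes\Phi_2$. By Kings' theorem \cite{Kin15}, in the form given in \cite[\S7.2]{LSZ22}, the $\GL_2$ Eisenstein class of weight $t$ has bounded denominator after multiplication by $c^2-c^{-t}$. Here $c>1$ is any integer prime to $6p$ and congruent to $1$ modulo the tame level. If we also take $c\equiv1+p\bmod p^2$, this factor has valuation $1+v_p(t+2)$.

Pushing forward according to $\ft_\nu$ gives classes with bounded denominators in the \'etale $H^4$ of the threefold of level $U\Kl(p)$ over $F_\nu$. The representation $\Pi'$ does not contribute to geometric cohomology in degree $4$. So there is a fixed integral Hecke operator which kills that cohomology and is non-zero on the relevant eigenspace in degree $3$. For large $\nu$ it involves no prime dividing $m_\nu$. Apply this operator, then the Hochschild--Serre map, and then the fixed projection from $H^3$ to $V'$ determined by $\eta'$. We conclude that the Abel--Jacobi images
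\[ z_\nu\in H^1(F_\nu,V') \]
have bounded denominators with respect to $T'$.

They are unramified outside $S$ and $m_\nu$. Indeed, at the other primes $V'$ is unramified and pure of weight at most $-3$, so its local $H^1$ vanishes, and $\operatorname{Hom}(I_v,T')$ is torsion-free.

\emph{(ii) Their localisations.} Apply Theorem \ref{thm:LZ} at level $U_\nu$ to the twists of $\Pi'$ by all characters $\psi$ of $\Delta_\nu$. The ordinary classes for these twists are the products of $\eta'$ with the eigenvectors for $\Delta_\nu$ in $F_\nu\otimes\overline\QQ_p$. The constant in the theorem depends on $\psi$ only through $\psi(p)$, which multiplies $\gamma$ and $\delta$.

By Fourier inversion, there are a Laurent polynomial $Q$ over $L'$ and a non-zero tangent vector $x$ of $V'^-$, independent of the system and of $\nu$, such that
\begin{equation}\label{eq:loc}
\loc^-\big(Q(\Frob_p)z_\nu\big)=\lambda_{\eta'}\big(E_{\br',\nu}(j')\big)\cdot\xi_\nu,\qquad\xi_\nu=\exp(\theta_\nu\otimes x),
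\end{equation}
in $H^1(F_\nu\otimes\Qp,V'^-)$.

\emph{(iii) The $\xi_\nu$ have bounded denominators.} For a fixed large $a$, the exponential is the connecting map for the tensor product of $V'^-$ with the exact sequence of Banach representations
\[ 0\to\Qp\to\mathbf B_{\mathrm{cris}}^{\varphi=1}\cap t^{-a}\mathbf B_{\dR}^+\to t^{-a}\mathbf B_{\dR}^+/\mathbf B_{\dR}^+\to0. \]
The components of $\theta_\nu\otimes x$ lie in the bounded set $W(\overline{\mathbf F}_p)\cdot x$. By the open mapping theorem they have bounded lifts. As $G_p$ is compact, the resulting cocycles are bounded. The torsion of $H^1(F_\nu\otimes\Qp,T'^-)$ also has bounded exponent, because $V'^-$ has no inertia invariants.

\emph{(iv) The limit.} After multiplication by a fixed power of $p$, equation \eqref{eq:loc} becomes an identity between integral classes. By Shapiro's lemma it has a limit
\[ \loc^-z=\lambda_{\eta'}(E'^{\,\fa})\,\xi. \]
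At $X=0$, the class $\xi$ specialises to $\exp(x)$, since $\theta_\nu$ has trace $1$. This is non-zero, because $\varphi$ does not have the eigenvalue $1$ on $\mathbf D_{\mathrm{cris}}(V'^-)$.

Now pass to a split extension of $\fa$. The prime $p$ splits completely in the new cyclic fields. So each new factor of $\theta_\nu$ is a unit of the group ring times the idempotent of one place above $p$. Hence the class $\xi$ for the extension is a unit times the base change of the class $\xi$ for $\fa$. Together with Proposition \ref{prop:norm}, this verifies the hypotheses of Proposition \ref{prop:criterion}.
\end{proof}

\subsection{Removing the powers of $p$}

\begin{corollary}\label{cor:integral}
For every good system $\fa$, we have $\rem(h\cdot E'^{\,\fa})=0$.
\end{corollary}

\begin{proof}
Each $\lambda_{\eta'}:M'\to\cO'$ is $R$-linear, so it commutes with \eqref{eq:rem}. By Proposition \ref{prop:regular}, it sends $\rem(hE'^{\,\fa})$ to a $p$-power torsion element of $\cO'[[X_1,\dots,X_{r-1}]]^{\oplus s}$, that is, to $0$. Since $M'$ is torsion-free, these functionals separate its elements.
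\end{proof}

\mychapter{Step 4: Passage to the limit}

\section{Proof of Theorem \ref{thmA}}

Let $\eta$ be an integral class belonging to $\Pi$. For a system $\fa$, let $E^\fa\in\Omega=\Lambda_0[[X]]$ be the image of $\lambda_\eta(E_\br^\fa)$. The series $D^{\ur}$, $D^{\rel}$ and $h$ now refer to the cyclotomic deformation of $T$.

\begin{theorem}\label{thm:family}
For every system $\fa$, the series $D^{\ur}$ divides $E^\fa$ in $\Lambda_0[[X]]$.
\end{theorem}

\begin{proof}
By Corollary \ref{cor:good} and Proposition \ref{prop:norm}, we may suppose that $\fa$ is good.

Let $j\equiv j_0\bmod(p-1)$ and $n\ge1$. Compose the map of Proposition \ref{prop:hasse} with $\lambda_\eta$. The result factors through a Hecke-equivariant map $M'\to\cO/p^n$, which sends $E'^{\,\fa}$ to $E^\fa(j)$.

Make $\cO/p^n$ into an $R$-module by means of $T(-j)$. For $v\notin S$, the trace of $\Frob_v$ acts on $M'$ as $v^{-q}$ times the Hecke operator $\mathsf T$ at $v$. It acts on $\cO/p^n$ as $v^{-1-r_2-j}$ times the same operator, and these two powers of $v$ are congruent modulo $p^n$. By Lemma \ref{lem:R}(a), our map is $R$-linear.

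Corollary \ref{cor:integral} now shows that $\rem(hE^\fa)$ vanishes at $j$ modulo $p^n$. This holds for all $n$ and infinitely many $j$, so $\rem(hE^\fa)=0$. Using Lemma \ref{lem:urrel}, we have proved that
\begin{equation}\label{eq:withh}
D^{\ur}\mid hE^\fa\qquad\text{for every good system $\fa$.}
\end{equation}

It remains to cancel $h$. Let $\fq=(\pi)$ be a prime of $\Omega$ of height one containing $h$. Then $p\notin\fq$, by Lemma \ref{lem:urrel}. We claim that the unramified structure is simple at $\fq$. This is clear away from $p$.

Suppose that $H^0(G_p,W_K^-)$ or $H^2(G_p,W_K^+)$ were non-zero. Then the character $G_p\to K^\times$ by which $T$ is twisted would take values algebraic over $L$. Evaluate it on inertia, and on a Frobenius lift fixing $\mu_{p^\infty}$. We find that $\fq$ contains non-zero elements of both $\Lambda_0$ and $\cO[[X]]$. This is impossible for a prime of height one not containing $p$, and the claim follows.

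By Proposition \ref{prop:generic}, there is a split extension $\fa'$ whose determinant $\widetilde D$ is not divisible by $\pi$. This extension is good, and has the same $h$. In the localisation of $\Omega[[Y]]$ at $(\fq,Y)$, the element $h$ is a unit times a power of $\pi$. So \eqref{eq:withh} for $\fa'$ shows that $\widetilde D$ divides $E^{\fa'}$ in that ring. Setting $Y=0$ and using Proposition \ref{prop:norm}, we get $D^{\ur}\mid E^\fa$ in $\Omega_\fq$.

At the primes of height one not containing $h$, the same divisibility follows directly from \eqref{eq:withh}. As $\Omega$ is factorial, the theorem is proved.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
Take the empty system in Theorem \ref{thm:family}. The unramified Selmer complex is then the $\Lambda_0$-component of Nekov\'a\v r's complex, which does not depend on $S$. Its $\wH^2$ is the cokernel of a square matrix of determinant $D^{\ur}$, and $E^\fa$ is the image of $\cL_\eta(\ft)$. Since $j_0$ was arbitrary, this proves the first assertion. The second follows from Theorem \ref{thm:periods}(c) and Remark \ref{rem:chi2}.
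\end{proof}

\section{Applications}\label{sect:applications}

\subsection{Selmer groups over $\QQ$}

No Hecke parameter at $p$ is a power of $p$ times a root of unity \cite[Proposition 3.2.1]{LZ21}. So for $j\in\ZZ$ and $\rho$ of finite order, the groups $H^0$ and $H^2$ of $G_p$ vanish on $V^\pm(-j-\rho)$. If $0\le j\le d$, the Hodge--Tate weights of $V^+(-j)$ are $\ge1$ and those of $V^-(-j)$ are $\le0$. The dimension formula of Bloch and Kato then gives
\begin{equation}\label{eq:panch}
H^1_\f(\Qp,V(-j-\rho))=H^1(\Qp,V^+(-j-\rho)).
\end{equation}

\begin{proof}[Proof of Theorem \ref{thmB}]
By \eqref{eq:panch}, the space $H^1_\f(\QQ,V(-j-\rho))$ is the kernel of the specialisation at $j+\rho$ of the square matrix representing the Selmer complex. Its dimension is at most the order of vanishing of the determinant. Now apply Theorem \ref{thmA} and Theorem \ref{thm:periods}(c).
\end{proof}

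\subsection{Varying the prime}

We shall compare $E^\fa(j)$ with cup products at hyperspecial level, whose integrality can be controlled for all $p$ at once.

\begin{proof}[Proof of Theorem \ref{thmC}]
We first make some choices which do not depend on $p$. By Remark \ref{rem:chi2}, choose $\chi_2$ of sign $(-1)^{j+1}$, with $\chi_1$ and $\chi_2$ both non-trivial, such that the completed $L$-function of $\Pi\otimes\chi_2^{-1}$ is non-zero at $\frac{1-d}2$.

For a Schwartz function $\Phi$ on $\Af^2\times\Af^2$ in the corresponding eigenspace, let $\cE^\Phi_{\mathrm{cl}}$ be the associated product of classical Eisenstein series of weights $d-j+1$ and $j+1$. These series are holomorphic, since their characters are non-trivial. The local zeta integrals generate the $L$-factors. So we can find a level $U$, a pair $\ft=(g,\Phi)$, and a class $\eta^{\sph}$ in cuspidal coherent $H^2$ belonging to $\Pi$, such that the cup product
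\[ P=\big\langle\iota_{g,*}\cE^\Phi_{\mathrm{cl}},\,\eta^{\sph}\big\rangle \]
is a non-zero algebraic number. Here $\iota_g$ is the standard embedding followed by $g$, and all the data are defined over a number field.

We exclude finitely many primes, so that the following hold: $p>d+2$; all the data are spherical at $p$; the function $\Phi$ is $p$-integral; $\eta^{\sph}$ extends to the smooth integral model; the branching map for the coefficient sheaves is $p$-integral; and $P$ is a unit. Let $p$ be any remaining admissible prime. Take $j_0=j$, and let $\eta$ be an integral ordinary class with the same component away from $p$ as $\eta^{\sph}$.

\emph{(i) The analytic side.} Let $\fa$ be a split extension of the empty system. Use the data $\ft_\nu$ of \S\ref{sect:E}, with spherical data at $p$, to form cup products with $\eta^{\sph}$. We write these as $P_\nu\theta_\nu$, with $P_\nu\in L[\Delta_\nu]$.

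The Eisenstein series involved have $p$-integral $q$-expansions. For the constant terms, this is because they are combinations of values of Bernoulli polynomials of degree less than $p-1$ at points of $\ZZ_{(p)}$. All the cup products can therefore be computed on smooth proper models over $\cO_{F_\nu}\otimes\Zp$. Hence $P_\nu\in\cO[\Delta_\nu]$.

We claim that $\lambda_\eta(E_{\br,\nu}(j))=c\,P_\nu$, for a constant $c\ne0$ which is independent of $\nu$ and $\fa$. Specialise at a character $\psi$ of $\Delta_\nu$, and decompose the Schwartz functions under the scalars. By Lemma \ref{lem:brauer}, the characters which occur are $(\chi_1\psi_1,\chi_2\psi_2)$, where the $\psi_i$ have $p$-power order and conductor dividing $m_\nu$. Since $\fa$ is split,
\[ \psi(p)=\psi_1(p)=\psi_2(p)=1. \]
On each eigenspace, the two sides are Euler products which differ only in their factors at $p$, by Theorem \ref{thm:periods}(b). These factors are non-zero, and they depend only on the local components at $p$. So their ratio does not depend on $\psi,\psi_1,\psi_2$, which proves the claim.

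Thus $c^{-1}E^\fa(j)$ lies in $\cO[[X]]$. By Proposition \ref{prop:norm}, its constant term is a unit times $P$. So $E^\fa(j)$ is a unit of $\cO[[X]][1/p]$. By Theorem \ref{thm:family}, so is the series $D^{\ur}$ for the lift $T(-j)$.

\emph{(ii) The algebraic side.} For $v\in S$, let $C_v^+$ be the subcomplex of the cochains of $G_v$ on $T(-j)$ which consists of all $0$-cochains, and of the $1$-cocycles whose class lies in $H^1_\f$ after inverting $p$. Its cone has no cohomology in degrees $\le0$, and has torsion-free $H^1$.

For any split extension of the empty system, these complexes define a Selmer structure $\cP_\f$ over $\cO[[X]]$ which is simple at every prime. By \eqref{eq:panch}, it agrees with the unramified structure after inverting $p$. So $\wC(\cP_\f)$ is represented by a square matrix, and by (i) its determinant $D_\f$ is a unit of $\cO[[X]][1/p]$.

Choose a split system of rank one by Lemma \ref{lem:cheb}, and apply Proposition \ref{prop:generic} to it with $\fq=(\varpi)$. This gives a split extension of the empty system for which $\varpi\nmid D_\f$. For this system, $D_\f$ is a unit of $\cO[[X]]$.

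Setting $X=0$, we see that the Selmer complex of $T(-j)$ for $\cP_\f$ is acyclic. After tensoring with $L/\cO$, its $H^1$ is $H^1_\f(\QQ,(V/T)(-j))$. So this group is zero.
\end{proof}

\subsection{Abelian surfaces}

\begin{proof}[Proof of Theorem \ref{thmD}]
Let $\Pi$ correspond to $A$, so that $V=V_pA\otimes L$. Let $\chi$ be a character of $\operatorname{Gal}(F/\QQ)$. We check that every sufficiently large prime $p$ of good ordinary reduction is admissible for $\Pi\otimes\chi$.

Such a prime is Klingen-ordinary, with $T^+$ given by the formal group of $A$. Let $\omega$ be the mod $p$ cyclotomic character. Inertia acts on $A[p]^{\mathrm{ss}}$ through $\omega,\omega,1,1$, so (H3) holds for $p\ge5$. Since $\End_\QQ(A)=\ZZ$, condition (H1) holds for large $p$ by the theorem of Faltings and Zarhin \cite{Zar85}.

For (H2) we use Serre's theorem on homotheties; see \cite{Win02}. It gives an integer $c\ge1$ such that, for all $p$, the image of $G_\QQ$ in $\GL(T_pA)$ contains the $c$-th power of every scalar in $\Zp^\times$. Fix one prime $\ell$ of good ordinary reduction, with Frobenius eigenvalues $a_1,\dots,a_4$. The numbers $a_i^2/\ell$ are not $\ell$-adic units, so they are not roots of unity. Let $\tau\in G_\QQ$ act on $T_pA$ as $\ell^{-c}$, and put
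\[ \sigma=(\Frob_\ell^{2c}\,\tau)^{[F:\QQ]}. \]
Then $\sigma$ fixes $F$, and by the Weil pairing it fixes $\mu_p$. Its eigenvalues on $T_pA$ are the numbers $(a_i^2/\ell)^{c[F:\QQ]}$. For large $p$, none of these is congruent to $1$ modulo a prime above $p$. This gives (H2).

Now suppose $L(A/F,1)\ne0$. Then $L(\Pi\otimes\chi,\frac12)\ne0$ for every $\chi$. For $p\nmid[F:\QQ]$, the group $\operatorname{Sel}_{p^\infty}(A/F)\otimes\cO$ is the direct sum of the groups $H^1_\f(\QQ,V/T)$ attached to the representations $\Pi\otimes\chi$. By Theorem \ref{thmC}, these all vanish for all but finitely many ordinary $p$.
\end{proof}

\end{document}
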